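\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{rmk}[prop]{\it Remark}

\begin{document}

\title[Strong Property (T) and Median Algebras]{{\bf\Large Strong Property (T) and Median Algebras of Finite Rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every action of a finitely generated group with Lafforgue's strong property (T) on a median algebra of finite rank has a finite orbit. No invariant metric or topology is assumed. In particular, such a group fixes a point whenever it acts by homeomorphisms on a dendrite or a real tree. The proof turns an action without finite orbits into fixed point free affine actions on Hilbert spaces, with arbitrarily small exponential growth.
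\end{abstract}

\begingroup
\def\uppercasenonmath#1{}
\let\MakeUppercase\relax
\maketitle
\endgroup

\section{{\bf Introduction}}

A \textit{median algebra} is a non-empty set $M$ with a ternary operation which is isomorphic to a subset of some cube $\{0,1\}^I$, closed under coordinatewise majority vote. A \textit{halfspace} is a subset $h\subset M$ whose indicator function is a non-constant morphism $M\to\{0,1\}$. We write $h^*$ for the complement of $h$. Two sets $h,k$ are said to \textit{cross} if the four intersections
\begin{align*}
h\cap k,\quad h\cap k^*,\quad h^*\cap k,\quad h^*\cap k^*
\end{align*}
are non-empty. The \textit{rank} of $M$ is the supremum of the sizes of families of pairwise crossing halfspaces. Totally ordered sets, real trees and dendrites have rank at most $1$. Examples of higher rank include finite products of these, the vertex sets of finite-dimensional CAT(0) cube complexes, and the asymptotic cones of mapping class groups. Background on median algebras can be found in \cite{Bow} and \cite{Rol}.

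Kazhdan's property (T) is an obstruction to \textit{isometric} actions on such objects. It forces bounded orbits on trees \cite{Alp,Wat}, on CAT(0) cube complexes \cite{NibRee}, and on all median metric spaces \cite{CDH}. In each case, the metric provides an invariant measure on the set of halfspaces, and hence a cocycle for a unitary representation.

A general action by automorphisms comes with no such measure. Fioravanti \cite{Fio} developed a structure theory for these actions in finite rank, while the main rigidity theorems in the literature concern lattices acting in rank one. Deroin and Hurtado \cite{DerHur} proved that irreducible lattices in higher rank semisimple Lie groups with finite centre are not left-orderable; see \cite{Mor} for the $p$-adic case. For dendrites, the following was obtained in \cite{DucMon} by means of bounded cohomology.

\begin{thm}[Duchesne--Monod]\label{Thm_DM}
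Let $G$ be a lattice in a simple algebraic group of rank at least two over a local field. Then every action of $G$ by homeomorphisms on a dendrite preserves a point or a pair of points.
\end{thm}

The proofs of these results rely on the ambient algebraic group. Duchesne and Monod asked whether property (T) alone leads to the same conclusion. Here we consider this problem for the strengthening of property (T) due to Lafforgue \cite{Laf}, and in arbitrary finite rank.

Let $G$ be a finitely generated group with word length $|\cdot|$. For $s,c\geq 0$, let $\mathcal{C}_{s,c}(G)$ be the completion of $\C[G]$ for the norm $\sup_\pi\|\pi(f)\|$, where $\pi$ runs over all representations on Hilbert spaces such that
\begin{align*}
\|\pi(g)\|\leq e^{s|g|+c},\quad\forall g\in G.
\end{align*}
We say that $G$ has \textit{strong property (T)} if there is $s>0$ such that, for every $c\geq 0$, some idempotent of $\mathcal{C}_{s,c}(G)$ acts in each of these representations as a projection onto the invariant vectors. This property holds for all lattices in products of higher rank simple groups over local fields \cite{Laf,Lia,dLdlS,dlS}. It also holds for cocompact lattices on $\tilde{A}_2$-buildings \cite{LdlSW}, including the exotic ones, which have no ambient algebraic group.

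\medskip
\noindent{\bf Question:} Does strong property (T) force a finite orbit on every dendrite, and more generally on every median algebra of finite rank?
\medskip

We show that the answer is yes.

\begin{thm}\label{Thm_1}
Let $G$ be a finitely generated group with strong property (T), acting by automorphisms on a median algebra of rank $r<\infty$. Then $G$ has an orbit with at most $2^r$ elements.
\end{thm}

In particular, such a group has a fixed point on every dendrite and every real tree on which it acts by homeomorphisms; see Corollary \ref{Cor_tree}. This extends Theorem \ref{Thm_DM} to all groups with strong property (T). Applied to totally ordered sets, Theorem \ref{Thm_1} also recovers the theorem of Deroin and Hurtado when all the simple factors have higher rank.

Lafforgue \cite{Laf} ruled out strong property (T) for infinite hyperbolic groups by constructing representations of slow growth. We follow the same strategy. An affine action of $G$ on a Hilbert space, with linear part $\pi$, will be said to have \textit{exponent at most} $\eta$ if
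\begin{align*}
\sup_{g\in G}e^{-\eta|g|}\|\pi(g)\|<\infty.
\end{align*}

\begin{thm}\label{Thm_2}
Let $G$ be a finitely generated group acting by automorphisms on a median algebra of finite rank, without finite orbits. Then, for every $\eta>0$, $G$ admits an affine action on a Hilbert space with exponent at most $\eta$ and no fixed point.
\end{thm}

Families of non-unitary representations were attached to trees by Pytlik and Szwarc \cite{PytSzw}, and to finite-dimensional CAT(0) cube complexes by Guentner and Higson \cite{GueHig}. These constructions use the invariant combinatorial metric. We only have quasi-invariant measures at our disposal, and the corresponding $\ell_2$-spaces give actions with a large exponent. In order to reduce it, we use quadratic variation along chains of halfspaces, which depends on no measure at all. On the real line, it is classical that the space of functions of bounded quadratic variation lies between the Besov spaces $B^{1/2}_{2,1}$ and $B^{1/2}_{2,\infty}$ \cite{BerPee,Pee}. Hence an arbitrarily small amount of interpolation with $L_2$ turns it into a Hilbert space. We extend this fact to partially ordered sets of finite width. Then we cover the set of halfspaces by posets of width at most $2r$, in such a way that each element of $G$ mixes only a controlled number of them.

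Let us indicate the limits of these results. The method requires non-unitary representations, so it does not answer the question of \cite{DucMon} for the ordinary property (T). Moreover, the hypothesis on the rank cannot be removed; see Remark \ref{Rmk_rank}.

\subsection{Organisation of the paper}
Section \ref{Sec_posets} contains the analysis on posets of finite width. In Section \ref{Sec_affine}, we use it to construct affine actions. Theorems \ref{Thm_1} and \ref{Thm_2} are proved in Section \ref{Sec_orbits}, and Section \ref{Sec_trees} gives two applications involving real trees.

\section{{\bf Quadratic variation on posets of finite width}}\label{Sec_posets}

All Hilbert spaces will be complex. In this section, we fix $\varepsilon\in(0,1)$, a countable poset $P$, and a summable function $\nu:P\to(0,\infty)$, which we view as a measure. Subsets of $P$ carry the induced order and the restriction of $\nu$.

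The \textit{width} of $P$ is the supremum of the sizes of its antichains. By Dilworth's theorem \cite{Dil}, a poset of width at most $w<\infty$ can be partitioned into $w$ chains, some of which may be empty. A subset $U\subset P$ is an \textit{up-set} if $p\in U$ and $p\leq q$ imply $q\in U$. A subset is \textit{convex} if it is the difference of two up-sets. For $D\subset P$, we set
\begin{align*}
\partial D=\{(p,q)\in P\times P\ :\ \text{exactly one of }p,q\text{ belongs to }D\}.
\end{align*}

Let $t>0$. A $t$\textit{-test} on $P$ is a pair $\tau=(\omega,\alpha)$ of positive measures, on $P\times P$ and $P$ respectively, such that:
\begin{itemize}
\item $\alpha(P)\leq 1$, and $\omega(\partial U)\leq 1$ for every up-set $U$;
\item $\alpha$ and both marginals of $\omega$ are bounded above by $t\nu$.
\end{itemize}
Since $\partial U=\partial(P\setminus U)$, this notion does not change when the order is reversed. If $D$ is convex, then $\omega(\partial D)\leq 2$. For any $D\subset P$, the up-sets of $D$ are exactly the intersections of $D$ with up-sets of $P$. Thus a $t$-test on $D$ is a $t$-test on $P$, and a $t$-test on $P$ restricts to a $t$-test on $D$.

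For $F:P\to\C$ and $l\in\Z$, we define
\begin{align*}
\cE_\tau(F)&=\int |F(p)-F(q)|^2\,d\omega(p,q)+\int|F|^2\,d\alpha,\\
W_l^P(F)&=\sup\left\{\cE_\tau(F)\ :\ \tau\text{ is a }2^l\text{-test on }P\right\},\\
N_P(F)&=\sum_{l\in\Z}2^{-\varepsilon l}\,W_l^P(F).
\end{align*}
Then $N_P^{1/2}$ is a seminorm with values in $[0,\infty]$. By Fatou's lemma, it is lower semicontinuous for pointwise convergence.

\begin{lem}\label{Lem_basic}
Let $F:P\to\C$.
\begin{itemize}
\item[(i)] If $N_P(F)<\infty$, then $F\in\ell_2(P,\nu)$.
\item[(ii)] For every $p\in P$, we have $N_P(F)\geq(\nu(p)/2)^\varepsilon|F(p)|^2$.
\item[(iii)] If $F$ is the indicator function of an up-set, then $N_P(F)<\infty$.
\end{itemize}
\end{lem}
\begin{proof}
For (i), use the $2^l$-test $(0,2^l\nu)$, where $2^l\nu(P)\leq 1$. For (ii), use the $2^l$-test $(0,\delta_p)$, where $l$ is the least integer with $2^l\nu(p)\geq 1$. In (iii), we have $W_l^P(F)\leq 2\min\{1,2^l\nu(P)\}$, and the series converges because $0<\varepsilon<1$.
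\end{proof}

Our goal is to show that $N_P$ is equivalent to a \textit{quadratic form}, by which we mean the square of a Hilbertian seminorm. We begin with chains, where this is a variant of the Besov space estimates recalled in the introduction.

\begin{lem}\label{Lem_chain}
Assume that $P$ is totally ordered. Then there is a quadratic form $Q_P$ on the space $\{F : N_P(F)<\infty\}$ such that $Q_P\leq N_P\leq CQ_P$, where $C$ depends only on $\varepsilon$.
\end{lem}
\begin{proof}
For $p\in P$, let $x_p=\nu(\{q : q<p\})$ and $I_p=(x_p,x_p+\nu(p))$. These intervals are disjoint, they are ordered like $P$, and their union has full measure in $[0,\nu(P)]$. Given $F$ with $N_P(F)<\infty$, let $f\in L_2(\R)$ be equal to $F(p)$ on $I_p$ and to $0$ elsewhere. Let $\cD_l$ be the partition of $\R$ into dyadic intervals of length $2^{-l}$, and let $E_l$ be the associated averaging operator. We put
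\begin{align*}
d_l=E_{l+1}f-E_lf,\qquad a_l=2^l\|d_l\|_2^2,\qquad Q_P(F)=\sum_{l\in\Z}2^{-\varepsilon l}a_l.
\end{align*}
By orthogonality,
\begin{align}\label{eq_tail}
2^l\|f-E_lf\|_2^2=\sum_{k\geq l}2^{l-k}a_k.
\end{align}

First we prove that $a_l\leq W_l^P(F)$. Let $\rho$ be $2^{2l}$ times the Lebesgue measure on $\bigcup_{I\in\cD_l}I\times I$. Each square $I\times I$ has mass $1$, and both marginals of $\rho$ have density $2^l$. Define
\begin{align*}
\omega(p,q)=\rho(I_p\times I_q),\qquad \alpha(p)=\rho\big(I_p\times(\R\setminus[0,\nu(P)])\big).
\end{align*}
An interval $I\in\cD_l$ contributes to $\alpha$ only if it contains $\nu(P)$ in its interior. For an up-set $U$, it contributes to $\omega(\partial U)$ only if it contains $\nu(P\setminus U)$ in its interior. Hence $\tau=(\omega,\alpha)$ is a $2^l$-test, and
\begin{align*}
2a_l\leq 2\cdot 2^l\|f-E_lf\|_2^2=\int|f(x)-f(y)|^2\,d\rho(x,y)\leq 2\cE_\tau(F).
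\end{align*}
This gives $Q_P\leq N_P$.

Now let $\tau=(\omega,\alpha)$ be any $2^l$-test. We may assume that $\omega$ vanishes on the diagonal. Spread each mass $\omega(p,q)$ uniformly on $I_p\times I_q$, and each mass $\alpha(p)$ uniformly on $I_p$. We obtain measures $\tilde\omega$ on $\R^2$ and $\tilde\alpha$ on $\R$ such that $\tilde\alpha$ and the marginals of $\tilde\omega$ have density at most $2^l$. Suppose that $z\in\R$ lies between a point of $I_p$ and a point of $I_q$, with $p\neq q$. Then $(p,q)\in\partial U\cup\partial U'$, for the up-sets
\begin{align*}
U=\{u\in P\ :\ x_u+\nu(u)>z\},\qquad U'=\{u\in P\ :\ x_u\geq z\}.
\end{align*}
So the pairs $(x,y)$ separated by $z$ have $\tilde\omega$-mass at most $2$. Therefore, for any interval $J$, the pairs with exactly one coordinate in $J$ have mass at most $4$. The function $d_k$ takes a constant value $d_k(J)$ on each $J\in\cD_{k+1}$, so
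\begin{align*}
\int|d_k(x)-d_k(y)|^2\,d\tilde\omega(x,y)\leq 8\sum_{J\in\cD_{k+1}}|d_k(J)|^2=16a_k.
\end{align*}
Since $|d_k|$ is constant on each interval of $\cD_k$, we also have $\int|d_k|^2\,d\tilde\alpha\leq\|d_k\|_\infty^2\leq a_k$. Moreover, $E_lf=\sum_{k<l}d_k$ pointwise, because $E_kf\to 0$ uniformly as $k\to-\infty$. Writing $f=(f-E_lf)+E_lf$ and using the triangle inequality, we get
\begin{align*}
\cE_\tau(F)^{1/2}\leq 3\cdot 2^{l/2}\|f-E_lf\|_2+5\sum_{k<l}a_k^{1/2}.
\end{align*}
Let $u_k=2^{-\varepsilon k/2}a_k^{1/2}$. By \eqref{eq_tail},
\begin{align*}
2^{-\varepsilon l/2}W_l^P(F)^{1/2}\leq 3\sum_{k\geq l}2^{-(1-\varepsilon)(k-l)/2}u_k+5\sum_{k<l}2^{-\varepsilon(l-k)/2}u_k.
\end{align*}
The right hand side is the convolution of $(u_k)$ with a summable sequence depending only on $\varepsilon$. Taking $\ell_2$-norms, we conclude that $N_P(F)\leq CQ_P(F)$.
\end{proof}

In order to pass to finite width, we merge chains two at a time. The order that we use is a greedy linear extension, a notion coming from the study of jump numbers; see \cite{Riv}.

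\begin{lem}\label{Lem_greedy}
Assume that $P$ is the disjoint union of two chains. Then the order of $P$ extends to a total order $\prec$ for which every up-set of $P$ is a union of at most two intervals.
\end{lem}
\begin{proof}
Suppose first that $P$ is finite. We enumerate $P$ by repeatedly removing a minimal element of what remains, choosing it in the same chain as the previous one whenever this is possible. The resulting order $\prec$ extends that of $P$. It consists of non-empty runs $R_1\prec\cdots\prec R_m$, lying alternately in the two chains. Let $x_n$ be the first element of $R_n$.

Let $n\leq m-2$. When the run $R_n$ ended, the least remaining elements of the two chains were $x_{n+1}$ and $x_{n+2}$, and the latter was not minimal. Hence $x_{n+1}<x_{n+2}$. Now let $U$ be a non-empty up-set, and let $R_n$ be the first run that it meets. If $n\leq m-2$, then $U$ contains $x_{n+2}$, which lies in the same chain as $R_n$. So it contains $x_k$, and thus $R_k$, for all $k\geq n+2$. Since $U$ meets each run in a final segment, both $U\cap R_n$ and $U\setminus R_n$ are intervals for $\prec$.

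For infinite $P$, choose such an order on each term of an exhausting sequence of finite subsets, and pass to a pointwise convergent subsequence. The limit has the required property, since a failure would be witnessed by five elements.
\end{proof}

\begin{prop}\label{Prop_width}
Assume that $P$ has width at most $w<\infty$. Then there is a quadratic form $Q_P$ on the space $\{F : N_P(F)<\infty\}$ such that
\begin{align*}
C^{-1}Q_P\leq N_P\leq CQ_P,
\end{align*}
where $C$ depends only on $w$ and $\varepsilon$.
\end{prop}
\begin{proof}
We may assume that $w\geq 2$. Partition $P$ into chains $A_1,\ldots,A_w$. For $i<j$, let $L_{ij}$ be the set $A_i\cup A_j$, with the total order given by Lemma \ref{Lem_greedy}.

Every up-set of $L_{ij}$ is an up-set for the order induced by $P$, so a $t$-test on $P$ restricts to a $t$-test on $L_{ij}$. Any two points of $P$ lie in a common $L_{ij}$, and therefore
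\begin{align*}
N_P(F)\leq\sum_{i<j}N_{L_{ij}}(F).
\end{align*}
Conversely, let $U$ be an up-set of $P$. Then $U\cap L_{ij}$ is a union of at most two intervals, so its boundary is contained in the union of the boundaries of four up-sets of $L_{ij}$. Thus, if $\tau$ is a $t$-test on $L_{ij}$, then $\tau/4$ is a $t$-test on $P$. This gives $N_{L_{ij}}(F)\leq 4N_P(F)$. By Lemma \ref{Lem_chain}, we can take $Q_P=\sum_{i<j}Q_{L_{ij}}$.
\end{proof}

\section{{\bf Affine actions of small exponent}}\label{Sec_affine}

From now on, $G$ is a group with a finite symmetric generating set $S$. This section is devoted to the following criterion.

\begin{prop}\label{Prop_affine}
Let $G$ act on a non-empty countable set $X$, let $r\geq 1$, and let $\cH$ be a $G$-invariant family of subsets of $X$ with no $r+1$ pairwise crossing members. Assume that, for every finite set $A\subset X$, there are $h,k\in\cH$ in the same orbit such that $A\cap h=\emptyset$ and $A\subset k$. Then, for every $\eta>0$, $G$ admits an affine action on a Hilbert space with exponent at most $\eta$ and no fixed point.
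\end{prop}

We keep these hypotheses until the end of the section, and we fix $\varepsilon\in(0,1)$.

First we choose quasi-invariant measures, by the averaging device of \cite{DKN}. Let $\kappa$ be a positive integer with $2^\kappa>|S|$, so that $\sum_g 2^{-\kappa|g|}<\infty$. Take a positive summable function $\mu_0$ on $X$, and let $\mu$ be the probability measure proportional to $x\mapsto\sum_g2^{-\kappa|g|}\mu_0(gx)$. By hypothesis, for every $n\geq 1$, there are $h_n,k_n\in\cH$ in the same orbit such that
\begin{align}\label{eq_deep}
\mu(h_n)\leq 4^{-n},\qquad\mu(k_n^*)\leq 4^{-n}.
\end{align}
We replace $\cH$ by the union of the orbits of all the sets $h_n$ and $h_n^*$. This family is countable, it is closed under complements, it contains neither $\emptyset$ nor $X$, and it still has no $r+1$ pairwise crossing members.

Take a positive summable function $\nu_0$ on $\cH$, invariant under complements, with $\nu_0(h_n)\geq 2^{-n}$ and $\nu_0(k_n)\geq 2^{-n}$. Define $\nu(h)=\sum_g2^{-\kappa|g|}\nu_0(gh)$. Then $\nu$ is summable, $\nu\geq\nu_0$, $\nu(h^*)=\nu(h)$, and
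\begin{align}\label{eq_qi}
\mu(gx)\leq 2^{\kappa|g|}\mu(x),\qquad\nu(gh)\leq 2^{\kappa|g|}\nu(h),\qquad\forall g\in G,\ \forall x\in X,\ \forall h\in\cH.
\end{align}

Next we sort the members of $\cH$ by size, as in Lomonosov's bound for families without many pairwise crossing sets; see \cite{KPT}. All families of sets are ordered by inclusion. Let $\overline\cH$ be the closure of $\cH$ in $\{0,1\}^X$. Crossing is witnessed by finitely many points, so $\overline\cH$ has no $r+1$ pairwise crossing members either. For $j\geq 1$, let $\cB_j$ be the set of maximal elements of
\begin{align}\label{eq_class}
\left\{b\in\overline\cH\ :\ 2^{-j-1}<\mu(b)\leq 2^{-j}\right\}.
\end{align}
For $b\in\cB_j$, we define
\begin{align*}
P_b=\left\{h\in\cH\ :\ h\subset b,\ \mu(h)>2^{-j-1}\right\},\qquad P_b^*=\{h^*\ :\ h\in P_b\}.
\end{align*}
These are convex subsets of $\cH$.

\begin{lem}\label{Lem_cover}
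Let $j\geq 1$.
\begin{itemize}
\item[(i)] Every point of $X$ belongs to at most $r$ members of $\cB_j$.
\item[(ii)] For every $b\in\cB_j$, the poset $P_b$ has width at most $2r$.
\item[(iii)] Every non-empty chain of sets $h\in\cH$ with $2^{-j-1}<\mu(h)\leq 2^{-j}$ is contained in $P_b$ for some $b\in\cB_j$.
\end{itemize}
\end{lem}
\begin{proof}
Let $h,k\in\overline\cH$ be incomparable sets of measure at most $1/2$, with a common point $x$. Then $\mu(h\cup k)\leq 1-\mu(x)<1$, so $h$ and $k$ cross. Hence an antichain of sets of measure at most $1/2$ in $\overline\cH$ covers each point at most $r$ times. This proves (i). It also shows that an antichain of size $n$ in $P_b$ satisfies $n2^{-j-1}\leq r\mu(b)\leq r2^{-j}$, which gives (ii). Finally, the family \eqref{eq_class} is closed under unions of non-empty chains, so (iii) follows from Zorn's lemma.
\end{proof}

For $F:\cH\to\C$, we set
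\begin{align*}
N(F)=\sum_{j\geq 1}2^{\varepsilon j}\sum_{b\in\cB_j}N_{P_b}(F),
\end{align*}
where each $N_{P_b}$ is defined using $\nu$. Let $E$ be the space of all $F$ such that $N(F)<\infty$ and $F(h^*)=-F(h)$ for every $h\in\cH$.

\begin{lem}\label{Lem_Hilbert}
The space $E$ admits a Hilbert space norm equivalent to $N^{1/2}$.
\end{lem}
\begin{proof}
By Lemma \ref{Lem_cover}(iii), every $h\in\cH$ belongs to some $P_b\cup P_b^*$. By Lemma \ref{Lem_basic}(ii), $N^{1/2}$ is therefore a norm on $E$ for which the evaluations are continuous. A Cauchy sequence thus converges pointwise, and lower semicontinuity shows that it converges in norm. By Lemma \ref{Lem_cover}(ii) and Proposition \ref{Prop_width}, $N$ is equivalent to the quadratic form $\sum_j2^{\varepsilon j}\sum_{b\in\cB_j}Q_{P_b}$.
\end{proof}

The next lemma is the main estimate. The distortion in \eqref{eq_qi} only enters through a small power and a logarithm.

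\begin{lem}\label{Lem_growth}
Let $g\in G$ and $m=\kappa|g|$. Then
\begin{align*}
N(F\circ g)\leq 144\,r^2(2m+1)^2\,2^{2\varepsilon m}N(F),\quad\forall F\in E.
\end{align*}
\end{lem}
\begin{proof}
For $b\in\cB_j$ and $c\in\cB_k$, let us write $b\to c$ if $gP_b$ meets $P_c\cup P_c^*$. We claim that
\begin{align}\label{eq_shift}
b\to c\quad\Longrightarrow\quad|j-k|\leq m.
\end{align}
Indeed, by \eqref{eq_qi}, every $h\in gP_b$ satisfies
\begin{align*}
2^{-j-1-m}<\mu(h)\leq 2^{-j+m},\qquad\mu(h^*)\geq 2^{-m-1}.
\end{align*}
If $h\in P_c$, the first two inequalities give $|j-k|\leq m$. If $h\in P_c^*$, then $\mu(h)\geq 1/2$ and $\mu(h^*)\leq 2^{-k}$, so $j$ and $k$ both lie in $\{1,\ldots,m+1\}$. This proves \eqref{eq_shift}.

Now fix $c\in\cB_k$ and $j\geq 1$. By Lemma \ref{Lem_cover}(i), the sets $gb$ ($b\in\cB_j$) cover each point at most $r$ times. If $gP_b$ meets $P_c$, then $\mu(gb\cap c)\geq\mu(c)/2$, and this happens for at most $2r$ sets $b\in\cB_j$. If $gP_b$ meets $P_c^*$, then $\mu(gb)\geq 1/2$, which again happens for at most $2r$ of them. Together with \eqref{eq_shift}, this yields
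\begin{align}\label{eq_count}
\big|\{b\ :\ b\to c\}\big|\leq K,\qquad\text{where }K=4r(2m+1).
\end{align}

Next, fix $b\in\cB_j$ and let $R=gP_b$. This poset is a union of $2r$ chains. We split each of them according to whether $\mu(h)\leq 1/2$, and according to the integer $k$ such that
\begin{align*}
2^{-k-1}<\min\{\mu(h),\mu(h^*)\}\leq 2^{-k}.
\end{align*}
By Lemma \ref{Lem_cover}(iii), each non-empty part is contained in $P_c$ or in $P_c^*$ for some $c\in\cB_k$. In view of \eqref{eq_shift}, $R$ is covered by a family $\mathcal{F}$ of at most $K$ convex subsets, each of the form $R\cap P_c$ or $R\cap P_c^*$ with $b\to c$.

Let $\tau$ be a $2^l$-test on $P_b$. By \eqref{eq_qi}, its image $(\omega,\alpha)$ under $g$ is a $2^{l+m}$-test on $R$. The set $Z=\bigcup_{D\in\mathcal{F}}\partial D\subset R\times R$ satisfies $\omega(Z)\leq 2K$. Let $\omega_1,\omega_2$ be the marginals of $\omega|_Z$, and let $\beta=\alpha+2\omega_1+2\omega_2$. Then
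\begin{align*}
\beta(R)\leq 9K,\qquad\beta\leq 5\cdot 2^{l+m}\nu.
\end{align*}
If $(p,q)\in (R\times R)\setminus Z$, then $p$ and $q$ lie in a common member of $\mathcal{F}$. On $Z$, we use the inequality $|F(p)-F(q)|^2\leq 2|F(p)|^2+2|F(q)|^2$. We obtain
\begin{align*}
\cE_\tau(F\circ g)\leq\sum_{D\in\mathcal{F}}\left(\int_{D\times D}|F(p)-F(q)|^2\,d\omega(p,q)+\int_D|F|^2\,d\beta\right)\leq 9K\sum_{D\in\mathcal{F}}W_{l+m}^D(F),
\end{align*}
because $\frac{1}{9K}(\omega|_{D\times D},\beta|_D)$ is a $2^{l+m}$-test on $D$.

If $D\subset P_c$, then $W_{l+m}^D(F)\leq W_{l+m}^{P_c}(F)$. The same is true if $D\subset P_c^*$, since taking complements reverses the order, preserves $\nu$, and changes the sign of $F$. Taking the supremum over $\tau$ and summing over $l$, we get
\begin{align*}
N_{P_b}(F\circ g)\leq 9K\,2^{\varepsilon m}\Bigg(\sum_{c\,:\,gP_b\cap P_c\neq\emptyset}N_{P_c}(F)+\sum_{c\,:\,gP_b\cap P_c^*\neq\emptyset}N_{P_c}(F)\Bigg).
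\end{align*}
Now multiply by $2^{\varepsilon j}$ and sum over $j$ and $b$. The count that led to \eqref{eq_count} shows that each $c\in\cB_k$ appears at most $K$ times in total. By \eqref{eq_shift}, we have $2^{\varepsilon j}\leq 2^{\varepsilon m}2^{\varepsilon k}$ each time it does. Hence $N(F\circ g)\leq 9K^22^{2\varepsilon m}N(F)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_affine}]
Choose $\varepsilon\in(0,1)$ such that $\varepsilon\kappa\log 2<\eta$. By Lemmas \ref{Lem_Hilbert} and \ref{Lem_growth}, the formula $\pi(g)F=F\circ g^{-1}$ defines a representation on the Hilbert space $E$ with $\sup_ge^{-\eta|g|}\|\pi(g)\|<\infty$.

For $x\in X$, let $\sigma_x:\cH\to\{0,1\}$ be the indicator function of the up-set $\{h : x\in h\}$. It vanishes on $P_b$ unless $x\in b$. If $x\in b$ and $b\in\cB_j$, then $2^{-j}\geq\mu(x)$, so there are only finitely many such $b$ by Lemma \ref{Lem_cover}(i). Lemma \ref{Lem_basic}(iii) then gives $N(\sigma_x)<\infty$. Since $\sigma_x(h)+\sigma_x(h^*)=1$, we have $\sigma_x-\sigma_y\in E$ for all $x,y\in X$. Fix $o\in X$. As $\sigma_o\circ g^{-1}=\sigma_{go}$, the maps $\Phi\mapsto\Phi\circ g^{-1}$ define an affine action on $\sigma_o+E$, whose linear part is $\pi$.

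Suppose that $\Phi\in\sigma_o+E$ is a fixed point. Then $N(\Phi)<\infty$, and $\Phi$ is constant on orbits, so
\begin{align*}
\Phi(h_n)+\Phi(k_n^*)=\Phi(k_n)+\Phi(k_n^*)=1,\quad\forall n\geq 1.
\end{align*}
Hence $|\Phi(p_n)|\geq 1/2$ for some $p_n\in\{h_n,k_n^*\}$. By \eqref{eq_deep} and Lemma \ref{Lem_cover}(iii), $p_n$ belongs to $P_b$ for some $b\in\cB_j$ with $j\geq 2n$. Since $\nu(p_n)\geq 2^{-n}$, Lemma \ref{Lem_basic}(ii) gives
\begin{align*}
N(\Phi)\geq\tfrac14\,2^{2\varepsilon n}\,2^{-\varepsilon(n+1)},\quad\forall n\geq 1,
\end{align*}
which is a contradiction.
\end{proof}

\section{{\bf Finite orbits}}\label{Sec_orbits}

We will say that $G$ has \textit{property} (F) if there is $\eta>0$ such that every affine action of $G$ on a Hilbert space with exponent at most $\eta$ has a fixed point. This does not depend on the generating set. The following facts are standard; compare \cite[Proposition 5.6]{Laf2}.

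\begin{lem}\label{Lem_F}
Strong property (T) implies property {\rm (F)}, and property {\rm (F)} passes to subgroups of finite index.
\end{lem}
\begin{proof}
Let $s>0$ be as in the definition of strong property (T). Consider an affine action $v\mapsto\pi(g)v+b(g)$ on a Hilbert space $H$, with exponent at most $s/2$. The cocycle identity gives $\|b(g)\|=O(|g|e^{s|g|/2})$. So the representation
\begin{align*}
\tilde\pi(g)(v,z)=(\pi(g)v+zb(g),z)
\end{align*}
on $H\oplus\C$ satisfies $\|\tilde\pi(g)\|\leq e^{s|g|+c}$ for some $c\geq 0$. Let $f_n\in\C[G]$ converge to the corresponding idempotent of $\mathcal{C}_{s,c}(G)$. Looking at the trivial representation, we see that $\sum_gf_n(g)\to 1$. Thus $\tilde\pi(f_n)(0,1)$ converges to an invariant vector of the form $(v,1)$, and $v$ is a fixed point.

Now let $G_1\subset G$ have finite index. An affine action of $G_1$ on $H$ with exponent at most $\eta$ induces an affine action of $G$ on $H^{[G:G_1]}$ with exponent at most $C\eta$, where $C$ does not depend on the action. If the induced action has a fixed point, then so does the original one.
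\end{proof}

\begin{prop}\label{Prop_poset}
If $G$ has property {\rm (F)}, then every action of $G$ by automorphisms on a poset of finite width has only finite orbits.
\end{prop}
\begin{proof}
Suppose that $P$ is an infinite orbit, and let $w$ be its width. Write $p\sim q$ if $p$ and $q$ have a common upper bound in $P$. A set of pairwise unrelated elements is an antichain, so we can choose such a set of maximal size. Let $p$ be one of its elements. Any two elements above $p$ are related, since otherwise they could replace $p$ and give a larger set. By transitivity of the action, this holds for every $p\in P$.

It follows that $\sim$ is an equivalence relation with at most $w$ classes. It is the equivalence relation generated by comparability. By symmetry, it also coincides with the relation of having a common lower bound. Let $X$ be an infinite class. Its stabiliser $G_1$ has finite index in $G$ and acts transitively on $X$. In particular, $X$ has no least element. Every finite subset of $X$ therefore has an upper bound and a strict lower bound in $X$.

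The sets $\{x\in X : x\leq p\}$, for $p\in X$, form a single $G_1$-orbit, and no $w+1$ of them cross pairwise. By the previous paragraph, they satisfy the hypotheses of Proposition \ref{Prop_affine}. So $G_1$ does not have property (F), which contradicts Lemma \ref{Lem_F}.
\end{proof}

We will use three basic properties of median algebras; see \cite{Bow,Rol}. Distinct points are separated by a halfspace. Finitely generated subalgebras are finite. Finally, Helly's theorem holds: if $Y$ is a finite subalgebra, and a family of halfspaces satisfies $Y\cap h\cap k\neq\emptyset$ for all of its members $h,k$, then some point of $Y$ belongs to all of them.

\begin{proof}[Proof of Theorem \ref{Thm_2}]
We prove the contrapositive. Assume that $G$ has property (F) and acts on a median algebra $M$ of rank at most $r$, where $r\geq 1$. Fix $o\in M$, and let $B_n$ be the ball of radius $n$ in $G$. We call a halfspace \textit{small} if it has three pairwise disjoint translates. This notion is $G$-invariant.

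\smallskip
\noindent\textit{Step 1. There is $n$ such that no small halfspace contains $B_no$.}

Otherwise, every finite subset of $X=Go$ is contained in a small halfspace, and hence it is disjoint from a translate of that halfspace. Then Proposition \ref{Prop_affine} applies to the intersections of the halfspaces with $X$, contradicting property (F).

\smallskip
\noindent\textit{Step 2. There is $i$ such that $B_io$ is not contained in a union of two small halfspaces.}

Suppose that $B_io\subset h_i\cup k_i$ for every $i\in\N$, with $h_i$ and $k_i$ small. Let $A=B_no$, with $n$ as in Step 1, and let $\mathcal{W}$ be the poset of halfspaces which meet $A$ without containing it. For $x,y\in A$, two incomparable halfspaces that contain $x$ but not $y$ must cross. So $\mathcal{W}$ has width at most $r|A|^2$.

If $g\in G$ and $i\geq n+|g|$, then $A\subset gh_i\cup gk_i$, and neither of these two sets contains $A$. Therefore both belong to $\mathcal{W}$. Let $\cU$ be a non-principal ultrafilter on $\N$, and consider the action of $G$ on the ultrapower of the poset of halfspaces. The orbits of $(h_i)$ and $(k_i)$ lie in the ultrapower of $\mathcal{W}$, which has the same width as $\mathcal{W}$. By Proposition \ref{Prop_poset}, these two elements are fixed by a normal subgroup $G_0$ of finite index.

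Since $G_0$ is finitely generated, it preserves $h_i$ and $k_i$ for $\cU$-almost every $i$. Choose such an $i$ for which $B_i$ meets every coset of $G_0$. Each of the sets
\begin{align*}
\{g\in G\ :\ go\in h_i\},\qquad\{g\in G\ :\ go\in k_i\}
\end{align*}
is a union of cosets of $G_0$ with three pairwise disjoint left translates. So each of them contains at most one third of the cosets. This is impossible, because their union contains $B_i$.

\smallskip
\noindent\textit{Step 3. There is a finite orbit.}

By Step 2 and Helly's theorem, applied to the subalgebra generated by $B_io$, there is a point $x\in M$ which belongs to no small halfspace. The same is then true of every point of $Gx$. Let $h$ be a halfspace separating two points of $Gx$. Neither $h$ nor $h^*$ is small.

Two incomparable halfspaces either cross, or are disjoint, or have disjoint complements. In the orbit $Gh$, there are no $r+1$ pairwise crossing members, no three pairwise disjoint members, and no three members with pairwise disjoint complements. By Ramsey's theorem, the width of $Gh$ is bounded by a number $w$ depending only on $r$. By Proposition \ref{Prop_poset}, $Gh$ is finite. A finite orbit in a poset is an antichain, so the stabiliser of $h$ has index at most $w$.

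Let $G_1$ be the intersection of all subgroups of index at most $w$. It has finite index because $G$ is finitely generated. Suppose that $gx\neq x$ for some $g\in G_1$, and take a halfspace $h$ with $x\in h$ and $gx\notin h$. We have just seen that $gh=h$, which is absurd. Hence $G_1$ fixes $x$, and $Gx$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_1}]
By Lemma \ref{Lem_F} and Theorem \ref{Thm_2}, there is a finite orbit. It generates a finite invariant subalgebra $Y$. Let $Y_0$ be the set of points of $Y$ lying in every halfspace $h$ with $|Y\cap h|>|Y|/2$. This set is invariant, and it is non-empty by Helly's theorem. A halfspace separating two points of $Y_0$ must divide $Y$ into two equal parts. Two such halfspaces either induce the same partition of $Y$, or cross. So there are at most $r$ of these partitions, and $|Y_0|\leq 2^r$.
\end{proof}

\begin{rmk}\label{Rmk_rank}
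Every infinite group $G$ acts without finite orbits on some median algebra of infinite rank. Indeed, consider the functions $f:\{0,1\}^G\to\{0,1\}$ which depend on finitely many coordinates and satisfy $f(1-x)=1-f(x)$. They form a median algebra under pointwise majority. The set of coordinates on which $f$ depends is finite and non-empty, so the stabiliser of $f$ is finite.
\end{rmk}

\section{{\bf Dendrites and real trees}}\label{Sec_trees}

Recall that a \textit{dendrite} is a compact, connected and locally connected metrisable space containing no simple closed curve. In a dendrite or a real tree, any two points $x,y$ are joined by a unique arc $[x,y]$. Sending $(x,y,z)$ to the common point of $[x,y]$, $[y,z]$ and $[z,x]$ defines a median algebra of rank at most $1$, and this structure is preserved by all homeomorphisms.

\begin{cor}\label{Cor_tree}
Let $G$ be a finitely generated group with strong property (T). Then every action of $G$ by homeomorphisms on a dendrite or a real tree has a fixed point.
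\end{cor}
\begin{proof}
By Theorem \ref{Thm_1}, there is an orbit with at most two points. Suppose that it is $\{x,y\}$, with $x\neq y$. The stabiliser of $x$ has index two, and it preserves the natural order of $[x,y]$. By Lemma \ref{Lem_F} and Proposition \ref{Prop_poset}, its orbits in $[x,y]$ are finite, so it acts trivially on this arc. Hence $G$ acts on $[x,y]$ through a single involution exchanging the endpoints, and such an involution has a fixed point.
\end{proof}

By \cite{LdlSW}, this applies to every cocompact lattice on an $\tilde{A}_2$-building.

Non-isometric actions on real trees also arise as rescaled limits, which leads to our last application. Let $G$ act by automorphisms on a group $\Gamma$. A \textit{cocycle} is a map $c:G\to\Gamma$ such that $c(gg')=c(g)\,g(c(g'))$. The set $H^1(G,\Gamma)$ is obtained by identifying $c$ with the cocycles $g\mapsto x^{-1}c(g)\,g(x)$, for $x\in\Gamma$. It parametrises the $\Gamma$-conjugacy classes of complements of $\Gamma$ in $\Gamma\rtimes G$.

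\begin{cor}
Let $G$ be a finitely generated group with strong property (T), acting by automorphisms on a hyperbolic group $\Gamma$. Then $H^1(G,\Gamma)$ is finite.
\end{cor}
\begin{proof}
We use the Bestvina--Paulin rescaling argument. Let $d$ be a word metric on $\Gamma$. In each class, choose a cocycle $c$ minimising $D(c)=\max_{s\in S}d(1,c(s))$. The formula $g\cdot x=c(g)\,g(x)$ defines an action of $G$ on the set $\Gamma$, and the minimality of $D(c)$ means that
\begin{align*}
\max_{s\in S}d(x,s\cdot x)\geq D(c),\quad\forall x\in\Gamma.
\end{align*}
For each $g\in G$, there is $C_g$, independent of $c$, such that the map $x\mapsto g\cdot x$ is $C_g$-Lipschitz and moves $1$ by at most $C_gD(c)$.

A cocycle is determined by its values on $S$. So, if $H^1(G,\Gamma)$ is infinite, there are minimising cocycles $c_n$ with $D(c_n)\to\infty$. An ultralimit of the pointed spaces $(\Gamma,d/D(c_n),1)$ is a real tree, on which $G$ acts by bi-Lipschitz homeomorphisms. Every point of this tree is moved a distance at least $1$ by some element of $S$. This contradicts Corollary \ref{Cor_tree}.
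\end{proof}

\end{document}
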